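\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}\newtheorem*{defn}{Definition}

\def\Z{\mathbb{Z}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\sD{\mathsf{D}}
\def\sK{\mathsf{K}}
\def\sS{\mathsf{S}}
\def\sT{\mathsf{T}}
\def\Tr{\operatorname{Tr}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\begin{document}
\title{Low-temperature Glauber dynamics on $\Z^d$ from a weak bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We run Glauber dynamics for the Ising model on $\Z^d$ at inverse temperature $\beta$, starting from independent spins which are `$+$' with probability $p$. Below the critical temperature, every $p>1/2$ is expected to lead to the plus phase. Morris proved that at zero temperature this is true asymptotically as $d\to\infty$. We prove the same at positive temperature: the critical density is $1/2+O(\sqrt{\log d/d})$, uniformly over $C\log d\le\beta\le\infty$.
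\end{abstract}

\maketitle

\section{Introduction}

Suppose that a disordered ferromagnet with a slight excess of `$+$' spins is suddenly cooled, with no external field. One expects the excess to select the phase in which the system settles. At zero temperature, Morris~\cite{Morris} showed that on $\Z^d$ the excess needed tends to zero with the dimension. In this paper we shall show that this remains true in the presence of thermal noise.

The process is defined as follows. Let $\beta\in(0,\infty]$, and give each site of $\Z^d$ an independent Poisson clock of rate one. Each ring carries an independent mark, uniform in $[0,1]$. When the clock at $x$ rings, and the spins of the neighbours of $x$ have sum $\Sigma$, the spin at $x$ becomes `$+$' if the mark is at most $(1+e^{-2\beta\Sigma})^{-1}$, and `$-$' otherwise. For $\beta=\infty$ we take the limit, which is the majority rule with fair tie-breaking.

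Let $X_t$ be the process started from independent spins of density $p$, and let $Y_t$ be the process started from all `$+$', with the same rings and marks. The law of $Y_t$ converges to the \emph{plus phase} $\mu^+=\mu^+_\beta$. Set
$$p_c(\Z^d,\beta):=\inf\big\{p:\text{the law of $X_t$ converges to }\mu^+_\beta\big\}.$$
By symmetry, $p_c(\Z^d,\beta)\ge1/2$ whenever $\beta$ exceeds its critical value $\beta_c(d)$. The following conjecture is folklore when $\beta=\infty$. For finite $\beta$ the question goes back to Liggett~\cite[Chapter IV, Open Problem 7]{Lig}; see~\cite{GS}.

\begin{conj}\label{conj}
If $d\ge2$ and $\beta>\beta_c(d)$, then $p_c(\Z^d,\beta)=1/2$.
\end{conj}

At zero temperature, Fontes, Schonmann and Sidoravicius~\cite{FSS} proved that all spins fixate at `$+$' if $p$ is close enough to $1$, and Morris~\cite{Morris} proved that $p\ge1/2+C\sqrt{\log d/d}$ suffices. Both proofs rely on two facts: a box of `$-$' spins in a sea of `$+$' cannot grow, and it can be removed one layer at a time. Neither argument is available at positive temperature, where droplets of every size keep appearing.

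For finite $\beta$, results for biased initial states were obtained on trees by Caputo and Martinelli~\cite{CM}, and on random regular graphs by Gheissari, Sly and Sohn~\cite{GSS}. These graphs are expanders. On the lattice, Gheissari and Sly~\cite{GS} recently proved that $p_c(\Z^2,\beta)\le p_0$ for all $\beta>\beta_c(2)$, where $p_0$ is a constant close to~$1$. For $d\ge3$ and large $\beta$ they obtained a similar bound, again close to $1$, assuming an estimate on mixing times. We know of no earlier low-temperature result on $\Z^d$, for finite $\beta$, which allows $p$ to be close to $1/2$. We shall prove the following theorem.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following holds. Let $d\ge2$ and $p=1/2+\eps$, where $0<\eps\le1/2$, and suppose that
$$\eps^2d\ge C\log d\qquad\text{and}\qquad C\log d\le\beta\le\infty.$$
Then, for all $t$ larger than a number depending only on $d$,
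$$\Pr\big(X_t(0)\ne Y_t(0)\big)\le\exp\big(-(\log t)^{1000}\big),$$
and almost surely each site has the same spin in $X_t$ and $Y_t$ at all sufficiently large times. In particular,
$$\sup_{\beta\ge C\log d}\ p_c(\Z^d,\beta)\to\frac12\qquad\text{as }d\to\infty.$$
\end{thm}

When $\beta=\infty$ we have $Y_t\equiv+$, so this contains Morris's theorem, up to the value of $C$. We have not proved Conjecture~\ref{conj} in any fixed dimension, and our method does not reach all subcritical temperatures. The restriction $\beta\ge C\log d$ is used in an essential way in Lemma~\ref{thin}.

Section~\ref{tools} collects some tools and outlines the proof. In Section~\ref{early} we follow the process up to a time polynomial in $d$. In Sections~\ref{wall} and~\ref{step} we bound the time needed to remove a large droplet, and in Section~\ref{proof} we prove Theorem~\ref{main}.

\section{Tools, and a sketch of the proof}\label{tools}

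Throughout, $C$ denotes an absolute constant whose value may change, and $\theta=e^{-2\beta}$. The Ising measure with field $h$ gives a configuration the weight $\theta^{j}e^{h\sum_x\sigma(x)}$, where $j$ is the number of edges whose ends disagree. We write $\pi_D$ for the measure on $D\subset\Z^d$ with `$+$' boundary conditions and no field. We use freely the monotonicity of these measures in the field and the boundary conditions, and that of the dynamics in the initial and boundary conditions~\cite{Lig}. All processes use the same rings and marks. The dynamics in $D$ has \emph{coupled} once the processes in $D$ with `$+$' boundary conditions, started from all `$+$' and from all `$-$', agree.

Our main tool is the following estimate. What matters is that its constants depend neither on $\beta$ nor on $d$.

\begin{thm}\label{mix}
There is an absolute constant $C_0$ such that, if $d\ge3$, $\beta\ge C_0\log d$ and $n=C_0d\log(L+1)$, then the dynamics in a cube of side $L$ has coupled by time $\exp(n^{100})$ with probability at least $1/2$.
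\end{thm}

For $d=2$, subexponential, quasi-polynomial and polynomial bounds were proved in~\cite{MT}, \cite{LMST} and~\cite{GG}, respectively. For $d=3$, Sugimine~\cite{Sug} gave a bound which is still exponential in $L$.

We need a few standard facts. In a graph of maximum degree $\Delta$, at most $(e\Delta)^j$ connected sets of size $j$ contain a given vertex. Next, the weights $w$ of an Ising ferromagnet satisfy $w(\sigma)w(\sigma')\le w(\sigma\wedge\sigma')w(\sigma\vee\sigma')$. The theorem of Ahlswede and Daykin~\cite{AD} therefore gives, for any sets of configurations $\mathcal A$ and $\mathcal B$,
\begin{equation}\label{AD}
w(\mathcal A)\,w(\mathcal B)\le w(\mathcal A\wedge\mathcal B)\,w(\mathcal A\vee\mathcal B).
\end{equation}
The expected number of paths of length $r$ ending at $x$ whose clocks ring in order within time $t$ is $(2dt)^r/r!$. This gives the following bound.

\begin{obs}\label{cone}
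Let $r\ge11dt$. Outside an event of probability $2^{-r}$, any two processes which agree initially within distance $r$ of $x$, and update all sites there, agree at $x$ after time $t$.
\end{obs}

The \emph{outer boundary} of a finite connected set is the set of edges joining it to the infinite component of its complement. If it has fewer than $m$ edges, then the set has $\ell^\infty$-diameter less than $m$, and fewer than $m^2$ sites.

\begin{lemma}\label{peierls}
Let $\beta\ge C_0\log d$, and let $\sigma$ and $\sigma'$ each have law $\pi_D$. Consider the set of sites which are `$-$' in at least one of them. The probability that a given site lies in a component of this set whose outer boundary has at least $m$ edges is at most $e^{-m}$.
\end{lemma}

\begin{proof}
In the random-cluster representation~\cite{Grim}, an edge whose ends disagree is closed, and each edge is closed with probability at most $2\theta$ given the others. So $j$ given edges all disagree with probability at most $(2\theta)^j$. An outer boundary is connected if we join edges lying on a common unit square~\cite{Tim}. Hence at most $j(Cd)^j$ outer boundaries of size $j$ surround the site. Half of the edges of the boundary must disagree in one of the two samples, so the probability is at most $\sum_{j\ge m}j(Cd)^j2^{j+1}(2\theta)^{j/2}\le e^{-m}$.
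\end{proof}

\begin{lemma}\label{field}
Consider two Ising measures on a finite set, with the same field $h$, which differ only in that $b$ of the boundary edges lead to `$+$' spins in the first and to `$-$' spins in the second. In any interval of length $\eta$ there is an $h$ for which a monotone coupling has at most $2\beta b/\eta$ disagreements in expectation.
\end{lemma}

\begin{proof}
The logarithm of the ratio of the partition functions lies in $[-2\beta b,2\beta b]$. Its derivative in $h$ is twice the expected number of disagreements.
\end{proof}

Call a ring \emph{thermal} if its mark is within $e^{-4\beta}$ of $0$ or $1$. Every other ring acts exactly as it would at zero temperature.

\begin{lemma}\label{zero}
At zero temperature, a cube of side $L$ with `$+$' boundary conditions becomes entirely `$+$' in expected time at most $CL^d$.
\end{lemma}

\begin{proof}
For $d=2$ this is proved in~\cite{FSS}. In general, split the cube into $L^{d-2}$ parallel squares, ordered lexicographically. If an initial segment of these squares is entirely `$+$' then it remains so, and the next square then dominates the two-dimensional dynamics.
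\end{proof}

We can now sketch the proof of Theorem~\ref{main}. Write
$$q(t):=\Pr\big(X_t(0)\ne Y_t(0)\big).$$
First we show that $q(t_0)\le\exp(-d^K)$ for some $t_0=d^{O(1)}$, where $K$ is a large constant. As in~\cite{Morris}, we compare the dynamics with bootstrap percolation. We control the latter by a spectral bound for small subsets of $\Z^d$, which also lets us absorb the noise. At the end, a multi-scale argument in the spirit of~\cite{FSS,GS} carries this bound to all later times. Theorem~\ref{mix} is strong enough, as a function of $d$, for the two stages to meet.

To prove Theorem~\ref{mix}, we let $G(\sigma)$ be the expected proportion of `$+$' spins in the cube a long time after starting from $\sigma$. Under any Gibbs measure, $G$ is typically insensitive to flipping a few spins. We join all `$-$' to all `$+$' by a chain of such measures, along which the mean of $G$ hardly changes. (Changing the domain gradually, and ignoring atypical configurations, are ideas used by Ganguly and Gheissari~\cite{GG}.) The main part of the chain slides a wall of `$-$' spins across the cube. We wrap the lattice into a helix, so that one step of the wall displaces only a single row of spins; this device was suggested by the theory of plane-like ground states~\cite{CL}. The configurations before and after a step can then be coupled so that they differ only in small clusters and thin strands, and these can be exchanged a few sites at a time.

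\section{A coupling up to polynomial time}\label{early}

In this section we assume the hypotheses of Theorem~\ref{main}, which force $d$ to be large. Set
$$K=2003,\qquad k_0=d^{K+2},\qquad t_0=d^3k_0,\qquad a=\eps d.$$

\begin{prop}\label{start}
$q(t_0)\le\exp(-d^K)$.
\end{prop}

We begin with the spectral bound. Results of this kind for the hypercube may be found in~\cite{BLL}.

\begin{lemma}\label{spec}
The adjacency matrix of a subgraph of $\Z^d$ with at most $d^r$ sites has norm at most $C(1+r)\sqrt d$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a unit vector supported on these sites, and let $\xi$ be a random site with law $f^2$. Fix a direction $i$, and let $\mu$ be the law of $\xi_i$ given the other coordinates. Let $H_i$ be its entropy, and $1-u$ its largest atom. Then $\sum_j\sqrt{\mu(j)\mu(j+1)}\le3\sqrt u$. Also $H_i\ge u\log(1/u)$ if $u\le1/2$, and $H_i\ge\log2$ otherwise. Considering the cases $u\le1/d$ and $u>1/d$, we obtain
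$$\sqrt u\le\frac1{\sqrt d}+\frac{C\sqrt d}{\log d}\,H_i.$$
By the chain rule, $\sum_i\Ex H_i$ is at most the entropy of $\xi$, which is at most $r\log d$. The quadratic form of the adjacency matrix at $f$ is at most $2\sum_i\Ex\sum_j\sqrt{\mu(j)\mu(j+1)}$, and the lemma follows.
\end{proof}

Write $d_S(y)$ for the number of neighbours of $y$ in $S$, and $e(S)$ for the number of edges inside $S$. Applying the lemma to $S$ together with its neighbours, we find an absolute constant $C_1$ such that
\begin{equation}\label{sparse}
2e(S)\le C_1\sqrt d\,|S|\quad\text{and}\quad\sum_yd_S(y)^2\le C_1^2d|S|\qquad\text{if }|S|\le2dk_0.
\end{equation}

Let $Q_0$ be the cube of radius $t_0^2$ about the origin. For the rest of this section we run $X$ and $Y$ in $Q_0$ with `$+$' boundary conditions. By Observation~\ref{cone}, this changes $q(t_0)$ by less than $e^{-k_0}$.

Call a site \emph{faulty} if its clock does not ring by time $d$, or if it receives a mark larger than $1-e^{-2\beta a}$ by time $t_0$. Sites are faulty independently, with probability at most $d^{-20}$. Let $A$ be the set of sites which are faulty or initially `$-$'. A \emph{seed} is a site of $Q_0$ which is faulty or has at least $d-a$ neighbours in $A$. Starting from the seeds, repeatedly add any site of $Q_0$ with at least $a/2$ neighbours in the current set, and let $B$ be the final set.

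As long as all `$-$' spins lie in $A\cup B$, a site of $Q_0\setminus B$ has fewer than $d-a/2$ neighbours in state `$-$'. It is not faulty, so each of its updates gives `$+$'. It follows that all `$-$' spins lie in $A\cup B$ until time $t_0$, and that
\begin{equation}\label{outside}
X_t=Y_t=+\ \text{ outside $B$, for all }t\in[d,t_0].
\end{equation}

\begin{lemma}\label{comp}
With probability at least $1-e^{-k_0}$, every component of $B$ has fewer than $k_0$ sites.
\end{lemma}

\begin{proof}
We use an argument of Aizenman and Lebowitz~\cite{AL}. Build $B$ one site at a time, seeds first. Each step merges at most $2d$ components. So if $B$ has a large component, then at some moment there is a component $S$ of size $j\in[k_0,2dk_0]$. Each non-seed in $S$ has at least $a/2$ earlier neighbours in $S$. By~\eqref{sparse}, there are at most $C_1\sqrt d\,j/a\le j/2$ of them. Hence there is a set $S'\subset S$ of at least $j/4$ sites which are either all faulty, or all have at least $d-a$ neighbours in $A$.

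For a fixed $S'$, the first event has probability at most $d^{-5j}$. In the second, $\sum_{y\in A}d_{S'}(y)$ exceeds its mean by at least $0.9a|S'|$. By Hoeffding's inequality and~\eqref{sparse}, this has probability at most
$$\exp\Big(-\frac{a^2|S'|}{C_1^2d}\Big)\le d^{-5j},$$
since $a^2/d=\eps^2d\ge C\log d$. The total probability is at most $|Q_0|\sum_{j\ge k_0}2(4ed)^jd^{-5j}\le e^{-k_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{start}]
Fix a set $S$ with $|S|<k_0$, run the dynamics in $S$ with `$+$' boundary conditions, and let $m_t$ be the number of `$-$' spins. By~\eqref{sparse}, at most $4C_1^2m_t/d\le m_t/2$ sites have $d/2$ or more neighbours in state `$-$'. Any other site is updated to `$-$' with probability at most $e^{-2\beta d}$. Thus
$$\frac{\mathrm d}{\mathrm dt}\Ex m_t\le-\frac12\Ex m_t+k_0e^{-2\beta d},$$
and so $\Ex m_d\le1/2$. The dynamics in $S$ therefore couples with probability at least $1/2$ in each interval of length $d$.

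Suppose that $X_{t_0}(0)\ne Y_{t_0}(0)$. By~\eqref{outside}, the origin lies in a component of $B$, and the dynamics in that component fails to couple during $[d,t_0]$. Summing over the possible components and using Lemma~\ref{comp}, we obtain
$$q(t_0)\le2e^{-k_0}+(2ed)^{k_0}2^{1-d^2k_0}\le\exp(-d^K).\qedhere$$
\end{proof}

\section{A sliding wall}\label{wall}

In this section we reduce Theorem~\ref{mix} to Proposition~\ref{onestep} below. Let $\Lambda$ be a cube of side $L$, and let $N=L^d$. If $\beta>n$, then with probability at least $3/4$ there is no thermal ring in $\Lambda$ before time $4CN$, and the theorem follows from Lemma~\ref{zero}. So we assume that $C_0\log d\le\beta\le n$, and set
$$k=\lceil n^3\rceil\qquad\text{and}\qquad T=\exp(k^{27}).$$
Note that $\beta d\le k$, and that $n$ is large, since $C_0$ is.

Let $\cL=\sum_{x\in\Lambda}\cL_x$ be the generator of the dynamics in $\Lambda$ with `$+$' boundary conditions. Let $g(\sigma)$ be the proportion of `$+$' spins in $\Lambda$, and let $G(\sigma)$ be the expectation of $g$ at an independent exponential time of mean $T$, starting from $\sigma$. Then $G$ is increasing, $0\le G\le1$, and $|\cL G|=|G-g|/T\le1/T$. If the dynamics has not coupled by time $T$ with probability $\delta$, then $G(+)-G(-)\ge(1-1/e)\delta/N$. It is therefore enough to prove that
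\begin{equation}\label{goal}
G(+)-G(-)\le\frac1{10N}.
\end{equation}

\begin{defn}
Consider an Ising measure $\nu$, with finitely many free spins, on a $2d$-regular graph containing $\Lambda$ as an induced subgraph. We call $\nu$ \emph{admissible} if either
\begin{itemize}
\item[(a)] its field lies in $[0,2/N]$, and every fixed spin in $\Lambda$ is `$-$'; or
\item[(b)] $\nu=\pi_D$ for some $D\subset\Lambda$.
\end{itemize}
A configuration is \emph{flat} if flipping any set of at most $k^8$ free spins changes $G$ by at most $e^{-k}$.
\end{defn}

\begin{lemma}\label{flat}
If $\nu$ is admissible, then $\nu(\textup{not flat})\le\exp(-k^{26})$.
\end{lemma}

\begin{proof}
Condition on the spins outside $\Lambda$, and remove the field. The removal changes probabilities by a factor of at most $e^4$. Let $\mu$ be the resulting measure, and $\cL'$ the generator of its dynamics.

In case (a), lowering the boundary spins can only lower $\cL_xG$, since $G$ is increasing, and the terms $\cL_xG$ for the fixed sites are non-negative. So $\cL'G\le\cL G\le1/T$. In case (b), similarly, $\cL'G\ge-1/T$. Since $\mu(\cL'G)=0$, in either case $\mu(|\cL'G|)\le2/T$, and so the Dirichlet form $-\mu(G\cL'G)$ is at most $2/T$.

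All flip rates are at least $e^{-4k}/2$. Hence, writing $\sigma^S$ for $\sigma$ with the set $S$ flipped,
$$\mu\big(|G(\sigma^{\{x\}})-G(\sigma)|\big)\le(8e^{4k}/T)^{1/2}$$
for each free site $x$. A flip changes the weight of a configuration by a factor of at most $e^{4k}$. So if $|S|\le k^8$, then $\mu(|G(\sigma^S)-G(\sigma)|)\le k^8e^{4k^9}(8e^{4k}/T)^{1/2}$. Now apply Markov's inequality, and sum over the at most $e^{k^9}$ sets $S\subset\Lambda$.
\end{proof}

We next define the helix. Set
$$\ell=\lceil e^{5n}\rceil,\qquad F=\ell^{d-2},\qquad R=\lceil16\beta\ell FN\rceil,\qquad M=R\lceil20\beta\ell F\rceil,$$
and note that $\ell MF\le e^{20nd}\le e^{k/200}$. Let $H$ be the graph on $\Z_\ell\times\Z$ in which $(i,y)$ is joined to $(i\pm1,y)$ by \emph{horizontal} edges, to $(i,y\pm1)$ by \emph{vertical} edges, and to $(i,y\pm M\ell^r)$, for $0\le r\le d-3$, by \emph{long} edges. We call $i$ the \emph{column} and $y$ the \emph{height}. The horizontal and vertical edges form the \emph{cylinder}. The map
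$$x\mapsto\big(x_1,\ x_2+M(x_3+\ell x_4+\dots+\ell^{d-3}x_d)\big)$$
embeds the cube $Q=\{0,\dots,\ell-2\}^d$ as an induced subgraph of $H$, at heights in $[0,MF)$.

Given $h$, let $\nu_a$ be the Ising measure on $H$ with field $h$ in which the spins are fixed to be `$-$' at heights $y<a$, and `$+$' at heights $y\ge a+MF$. These measures are translates of one another.

\begin{prop}\label{onestep}
There is an $h\in[1/N,2/N]$ such that, wherever $\Lambda$ is placed in $Q$, we have $|\nu_a(G)-\nu_{a-1}(G)|\le e^{-k/2}$ for every $a\ge1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{mix}, assuming Proposition~\ref{onestep}]
By Lemma~\ref{field}, there is a field $h'\in[0,1/N]$ for which the measures on $Q$ with `$+$' and `$-$' boundary conditions can be coupled with at most $4\beta d\ell^{d-1}N$ expected disagreements. The cube $Q$ contains at least $\ell^d/2N$ disjoint translates of $\Lambda$. On one of them, the probability of a disagreement is at most $8\beta dN^2/\ell\le e^{-2n}$. We place $\Lambda$ there. Since $h\ge h'\ge0$, and $Q$ is free under $\nu_0$, monotonicity gives $\nu_0(G)\ge\pi_Q(G)-e^{-2n}$.

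Under $\nu_{MF}$ the cube is entirely `$-$'. So by Proposition~\ref{onestep},
\begin{equation}\label{half}
G(-)\ge\nu_0(G)-e^{-k/4}\ge\pi_Q(G)-2e^{-2n}.
\end{equation}

It remains to compare $\pi_Q(G)$ with $G(+)$. Let $D$ satisfy $\Lambda\subset D\subset Q$ or $D\subset\Lambda$, so that $\pi_D$ is admissible, and let $\sigma,\sigma'$ be independent samples from $\pi_D$. We use cluster swapping~\cite{She}. Order the sites of $D$. Exchanging $\sigma$ and $\sigma'$ on those components of their disagreement set which meet the first $j$ sites is a weight-preserving involution. As $j$ increases, we thus pass from $\sigma$ to $\sigma'$ through configurations with law $\pi_D$, changing at most one component at each step.

By Lemmas~\ref{peierls} and~\ref{flat}, with probability at least $1-e^{-k}$ all the components have at most $k^8$ sites and all these configurations are flat. Hence $\Ex|G(\sigma)-G(\sigma')|\le e^{-k/2}$. For $x\in D$, the measure $\pi_{D\setminus\{x\}}$ is $\pi_D$ conditioned on $\sigma(x)=+$, which has probability at least $1/2$. It follows that
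$$|\pi_{D\setminus\{x\}}(G)-\pi_D(G)|\le2e^{-k/2}.$$
Removing the sites of $Q\setminus\Lambda$ one by one, and then those of $\Lambda$, gives $G(+)-\pi_Q(G)\le e^{-k/4}$. Together with~\eqref{half}, this proves~\eqref{goal}.
\end{proof}

\section{Moving the wall by one step}\label{step}

In this section we shall prove Proposition~\ref{onestep}. Call an edge of the cylinder \emph{broken} if its ends have different spins. We first show that broken edges are costly, apart from a bounded number in each column.

\begin{lemma}\label{broken}
There is an $h\in[1/N,2/N]$ with the following property. If $E$ is a set of edges, all horizontal or all vertical, which meets at most $c$ columns, then
$$\nu_a(\textup{every edge of $E$ is broken})\le e^{20\beta c}(2\theta)^{|E|}.$$
\end{lemma}

\begin{proof}
We may take $a=0$. The main task is to prove the bound for vertical edges with $c=\ell$.

For $0\le j<M$, let \emph{slice} $j$ consist of the sites $(i,j+Mz)$ with $0\le z<F$, indexed by $(i,z)$. Delete the $2\ell$ vertical edges leading to fixed spins, and join $(i,MF-1)$ to $(i,0)$ instead. This changes probabilities by a factor of at most $e^{6\beta\ell}$.

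For a configuration $\xi$ on a slice, let $\sD(\xi)$ be the weight of its field and of its horizontal and long edges, including those leading to fixed spins. We regard $\sD$ as a diagonal matrix. Let $\sK$ be the tensor product of $\ell F$ copies of $\left(\begin{smallmatrix}1&\theta\\\theta&1\end{smallmatrix}\right)$, and set $\sT=\sK^{1/2}\sD\sK^{1/2}$, which is positive definite with positive entries. Let $(S\xi)(i,z)=\xi(i,z+1\bmod F)$, and let $\sS$ be the corresponding permutation matrix, which commutes with $\sK$. The partition function is $\Tr(\sT^M\sS)$.

Requiring an edge to be broken replaces one factor of one copy of $\sK$ by $\left(\begin{smallmatrix}0&\theta\\\theta&0\end{smallmatrix}\right)$. This amounts to inserting a matrix of norm $\theta/(1-\theta)\le2\theta$ between two copies of $\sT$. By H\"older's inequality for traces, the probability that $j$ given vertical edges are broken in the modified graph is at most
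\begin{equation}\label{holder}
(2\theta)^j\,\frac{\Tr(\sT^M)}{\Tr(\sT^M\sS)}.
\end{equation}
Let $\lambda$ be the top eigenvalue of $\sT$, with positive unit eigenvector $\phi$, and put $u=\sK^{1/2}\phi$. Then $\sK\sD u=\lambda u$, and $\rho=\sD u^2/\lambda$ is a probability measure.

\medskip\noindent\underline{Claim 1}: For some $h\in[1/N,2/N]$, all other eigenvalues of $\sT$ are at most $2^{-1/R}\lambda$.

\smallskip
The matrix $\sT/\lambda$ is similar to the transition matrix $\sK(\xi,\eta)\sD(\eta)u(\eta)/\lambda u(\xi)$. Given its states at times $0$ and $R+1$, this Markov chain is an Ising model on $R$ consecutive slices. Apply Lemma~\ref{field} with $b=2\ell F$. We obtain a field $h$ and a $j\le R$ such that the laws of slice $j$, with both end slices `$+$' and with both `$-$', are within $1/4$ in total variation. By monotonicity, for any end slices the law of slice $j$ can be coupled with the first of these with at most $1/4$ expected disagreements. So $j$ steps of the chain contract total variation by a factor of $1/2$, and the claim follows.

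\medskip\noindent\underline{Claim 2}: $\langle\phi,\sS\phi\rangle\ge e^{-4\beta\ell}$.

\smallskip
Let $\xi$ have law $\rho$. Since $\lambda\phi=\sK^{1/2}\sD u$ and $\langle\phi,\sS\phi\rangle=\langle\phi,\sS^{-1}\phi\rangle$, we have
$$\langle\phi,\sS\phi\rangle=\Ex\,\frac{u(S\xi)}{u(\xi)}=\Ex\,\frac{u(S^{-1}\xi)}{u(\xi)}.$$
Put $f(\xi)=\log u(S\xi)-\log u(\xi)$. By Jensen's inequality,
$$2\log\langle\phi,\sS\phi\rangle\ge\Ex f(\xi)-\Ex f(S^{-1}\xi).$$
As $\lambda u=\sK\sD u$, a single flip changes $\log u$ by at most $2\beta$, and $f$ by at most $4\beta$. So it suffices to couple the laws of $\xi$ and $S^{-1}\xi$ with at most $2\ell$ expected disagreements.

Extend $\xi$ by `$-$' for $z<0$ and by `$+$' for $z\ge F$, and let $\xi'(i,z)=\xi(i,z-1)$. Now $\rho$ is the limiting law of the middle slice in a long chain of slices with free ends. The law of $\xi'$ arises in the same way, but with the row $z=0$ fixed to be `$-$', and the row $z=F$ set free. So $\xi'$ is stochastically smaller than $\xi$. It has exactly $\ell$ more `$-$' spins in the rows $0,\dots,F$, so a monotone coupling has $\ell$ expected disagreements. Finally, $S^{-1}\xi$ and $\xi'$ agree in the rows $1,\dots,F-1$, and the claim follows.

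\medskip
By Claim 1, the eigenvalues other than $\lambda$ contribute at most $2^{\ell F-M/R}\lambda^M\le e^{-4\beta\ell}\lambda^M/2$ in absolute value to each trace in~\eqref{holder}. By Claim 2, the ratio of the traces is then at most $4e^{4\beta\ell}$. Returning to $\nu_0$, a set $E$ of vertical edges is broken with probability at most
\begin{equation}\label{crude}
e^{6\beta\ell}\cdot4e^{4\beta\ell}(2\theta)^{|E|-2\ell}\le e^{20\beta\ell}(2\theta)^{|E|}.
\end{equation}

To finish, we use the positive definite transfer matrix $\sT_1$ from one column to the next, for which the partition function of $\nu_0$ is $\Tr(\sT_1^\ell)$. For horizontal edges, the argument for~\eqref{holder} gives the bound $(2\theta)^{|E|}$. For vertical edges, let $\Pi_i$ be the diagonal projection onto the event that the edges of $E$ in column $i$ are broken, with $\sT_1$ now written in the spin basis. H\"older's inequality gives the chessboard estimate~\cite{FILS}
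$$\Tr\prod_i(\Pi_i\sT_1)\le\prod_i\big(\Tr(\Pi_i\sT_1)^\ell\big)^{1/\ell}.$$
Divide by $\Tr(\sT_1^\ell)$. The $i$th factor on the right becomes the $\ell$th root of the probability that the $i$th event holds in every column. We bound this by~\eqref{crude} for the columns which $E$ meets, and by $1$ for the others.
\end{proof}

Fix this $h$, and fix $a\ge1$. A \emph{contour} is a component of the set of broken edges, where edges are joined if they lie on a common face of the cylinder. The \emph{skeleton} of a configuration is the union of its contours with more than $k$ edges.

We couple $\sigma\sim\nu_a$ and $\sigma'\sim\nu_{a-1}$ as follows. Sample $\sigma$, let $\gamma$ be its skeleton, and let $\gamma'$ be $\gamma$ moved down by one. Then sample $\sigma'$ from $\nu_{a-1}$ conditioned to have skeleton $\gamma'$. Thus, if $P$ is the law of $\gamma$, each possible pair has probability
\begin{equation}\label{joint}
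\frac{\nu_a(\sigma)\,\nu_{a-1}(\sigma')}{P(\gamma)}.
\end{equation}

Let $V$ be the set of sites at heights from $a-1$ to $a+MF-1$, so that $|V|\le e^{k/100}$. We call its top and bottom rows \emph{special}; each is fixed under one of the two measures and free under the other. Let $U$ be the set of sites $v$ for which the ten spins of $\sigma$ and $\sigma'$, at $v$ and its four neighbours in the cylinder, are not all equal. Thus $U$ consists of the sites where $\sigma\ne\sigma'$, and the ends of the edges which are broken in either. It is unchanged if we exchange $\sigma$ and $\sigma'$ on any set of sites.

Call a component of $U$, in the graph $H$, \emph{heavy} if it has more than $k^8$ sites, or meets an edge of $\gamma\cup\gamma'$, or meets a special row. Otherwise call it \emph{light}.

\begin{lemma}\label{thin}
With probability at least $1-e^{-k}$, each column contains at most $k^{20}$ sites of heavy components.
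\end{lemma}

\begin{proof}
A \emph{piece} of $\sigma$ is a contour with at most $k$ edges, or a single edge of its skeleton, and similarly for $\sigma'$. The \emph{size} of a piece is its number of edges, and its \emph{centre} is an end of one of them, chosen by a fixed rule. The \emph{shadow} of a piece of size $m$ is the square of radius $m+2$ about its centre in the cylinder. It has at most $49m^2$ sites. Two pieces are \emph{linked} if their shadows meet or are adjacent in $H$.

We first check that the shadows cover $U$. It is enough to consider a site $v$ with $\sigma(v)\ne\sigma'(v)$ which meets no edge of $\gamma\cup\gamma'$. The total number of vertical edges directly below $v$ which are broken in $\sigma$ or in $\sigma'$, counted with multiplicity, is odd. The two skeletons contribute equally to it. So some contour with at most $k$ edges has an odd number of edges directly below $v$. Since $k<\ell$, this contour is dual to a union of contractible cycles, and so has an even number of vertical edges in each column. It thus has an edge directly above $v$ as well, and $v$ lies in its shadow.

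Suppose that a family of pieces is arranged in a rooted tree, with each child linked to its parent. Attach each child at a site of the shadow of its parent which lies in, or next to, its own shadow. Call the family a \emph{witness} if its total size lies in $[k,2k]$, and this can be done so that the children of each piece of size $m$ use at most $49\lceil\sqrt m\rceil$ sites of attachment. The restriction is vacuous when $m=1$, so each contour in a skeleton contains a witness.

\medskip\noindent\underline{Claim}: Every connected family of at least $k^5$ pieces contains a witness.

\smallskip
Take a rooted spanning tree, with attachments, and prune it from the leaves upwards. At a piece of size $m$, let $w_1\ge w_2\ge\dots$ be the total sizes of the pruned subtrees hanging from the various sites of its shadow, padded with zeros. Keep only the first $c=49\lceil\sqrt m\rceil$ of these sites, so that the new pruned subtree has size $w=m+w_1+\dots+w_c$. By induction, the number of pieces in the unpruned subtree is at most
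$$1+\sum_{j\le c}w_j^5+49m^2w_c^5\le1+\Big(\sum_{j\le c}w_j\Big)^5\le w^5,$$
since $c^5-c\ge49m^2$. So $w\ge k$ at the root, and deleting leaves produces a witness, as claimed.

\medskip
There are at most $|V|(Cd)^w$ possible witnesses of size $w$. Indeed, we choose the centre of the root, and a plane tree labelled with sizes, in at most $C^w|V|$ ways. For a piece of size $m$, there are $C^m$ choices for its configuration ($\sigma$ or $\sigma'$), its shape and its set of attachment sites, because $(49m^2)^{98\sqrt m}\le C^m$. Listing children in the order of their attachment sites, we can assign them to these sites in $C^w$ ways. Finally, a child of size $m$ has at most $49m^2(2d+1)$ possible centres.

Fix a column, and call a piece \emph{near} if its centre is within $k^7$ columns of it. Consider a possible family of $k^7$ disjoint witnesses made of near pieces. A quarter of its edges belong to the same configuration and have the same direction, and they meet at most $3k^7$ columns. By Lemma~\ref{broken}, the probability that some such family is present is at most
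$$e^{60\beta k^7}\Big(\sum_{w\ge k}|V|(Cd)^w(2\theta)^{w/4}\Big)^{k^7}\le e^{60\beta k^7-\beta k^8/4}\le\frac{e^{-k}}\ell.$$
Here we used $\beta\ge C_0\log d$.

Suppose that there is no such family. Take a maximal family of disjoint witnesses made of near pieces, and \emph{mark} its pieces; there are at most $2k^8$. By the claim, the unmarked near pieces fall into connected clusters of fewer than $k^5$ pieces. Consider such a cluster whose shadows meet our column, and which is not linked to a marked piece. It spans fewer than $k^7/2$ columns, so it is linked to no other piece at all. Any component of $U$ meeting its shadows is then contained in them, and has at most $49k^7$ sites. Moreover, the cluster contains no skeleton edge, since it would then contain the whole contour, and hence a witness.

Each piece is linked to at most $Cdk^2\le k^3$ others. So the marked pieces, and the clusters linked to them, cover at most $Ck^{18}$ sites. Any other heavy site of the column lies in a component of at most $k^8$ sites which meets a special row within $k^8$ columns. There are at most $Ck^{16}$ such sites, and the lemma follows.
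\end{proof}

We are now ready to pass from $\sigma$ to $\sigma'$. To control the law of an intermediate configuration we keep track of the complementary one, as in the method of Jerrum and Sinclair~\cite{JS}.

\begin{proof}[Proof of Proposition~\ref{onestep}]
Let $\mathcal T$ be the event in Lemma~\ref{thin}. Order $V$ by column, from $0$ to $\ell-1$, and by height within a column. Let $I_j$ be the set of the first $j$ sites. Obtain $(\zeta_j,\zeta_j')$ from $(\sigma,\sigma')$ by exchanging the two configurations on the sites of $I_j$ in heavy components, and on the whole of each light component which meets $I_j$. Then $\zeta_0=\sigma$ and $\zeta_{|V|}=\sigma'$, and $\zeta_{j-1}$ and $\zeta_j$ differ in at most $k^8$ sites.

Fix $j\ge1$, and write $\zeta=\zeta_j$ and $\zeta'=\zeta_j'$. Let $\mu$ be the Ising measure with field $h$ whose fixed spins are those of $\nu_{a-1}$ on $I_j$, and those of $\nu_a$ elsewhere. Define $\mu'$ in the opposite way. Since components meeting the special rows are heavy, $\zeta$ and $\zeta'$ lie in the supports of $\mu$ and $\mu'$, respectively. The measure $\mu$ is admissible, because $a\ge1$.

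\medskip\noindent\underline{Claim}: For every set $\mathcal E$ of configurations, $\Pr(\mathcal T,\ \zeta\in\mathcal E)\le\exp(k^{25})\mu(\mathcal E)+e^{-k}$.

\smallskip
Let $i$ be the column of the $j$th site, and let $\Xi$ be the set of sites of heavy components in the columns $-1$, $0$, $i-1$, $i$ and $i+1$. On $\mathcal T$ we have $|\Xi|\le5k^{20}$, so there are at most $\exp(k^{22})$ possibilities for $\Xi$. We make three observations.

First, $(\zeta,\zeta',\Xi)$ determines $(\sigma,\sigma')$. Indeed, it determines $U$. The components meeting $\Xi$ were exchanged exactly on $I_j$. Any other component was exchanged entirely if it meets $I_j$, and not at all otherwise.

Second, the exchange preserves the combined weight of an edge in the two configurations, unless $\sigma\ne\sigma'$ at both of its ends and just one end is exchanged. Such an edge lies inside $\Xi$. Next, take the field to act on all of $V$. The meet of a configuration allowed by $\mu$ and one allowed by $\mu'$ is allowed by $\nu_a$, and their join is allowed by $\nu_{a-1}$. So by~\eqref{AD}, the product of the partition functions of $\mu$ and $\mu'$ is at most that for $\nu_a$ and $\nu_{a-1}$. Hence
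\begin{equation}\label{weights}
\nu_a(\sigma)\,\nu_{a-1}(\sigma')\le\exp(k^{22})\,\mu(\zeta)\,\mu'(\zeta').
\end{equation}

Third, we can almost read off $\gamma$ from either $\zeta$ or $\zeta'$. Assign each horizontal edge to the column of its left end. Obtain $\gamma^*$ from $\gamma$ by moving down by one the edges in columns $0,\dots,i-1$, and $\gamma^{**}$ by moving down the other edges. Each of these operations is injective. Every contour of $\sigma$, $\sigma'$, $\zeta$ or $\zeta'$ lies in a single component of $U$, and we can decide whether an edge belongs to a skeleton by exploring at most $k+1$ edges of its contour. If we start further than $k+3$ from $\Xi$ in the cylinder, then this exploration stays in a light component, or on one side of the cut. So the skeletons of $\zeta$ and $\zeta'$ agree with $\gamma^*$ and $\gamma^{**}$, respectively, except within distance $k+3$ of $\Xi$. In particular, they differ from them in at most $k^{23}$ edges.

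Call two sets of edges \emph{close} if they differ in at most $k^{23}$ edges. Only $C|V|$ edges are relevant, so a set is close to at most $\exp(k^{24})$ sets. Let $\cN(\gamma)$ be the set of configurations whose skeleton is close to $\gamma^{**}$. Then $\sum_\gamma\mu'(\cN(\gamma))\le\exp(k^{24})$. So, with probability at least $1-e^{-k}$, the skeleton $\gamma$ satisfies
\begin{equation}\label{typical}
\mu'\big(\cN(\gamma)\big)\le\exp(k^{24}+k)\,P(\gamma).
\end{equation}

Now sum~\eqref{joint} over the pairs for which $\mathcal T$ and~\eqref{typical} hold and $\zeta\in\mathcal E$. By the first observation and~\eqref{weights}, the result is at most
$$\exp(2k^{22})\sum_{\zeta\in\mathcal E}\mu(\zeta)\sum_\gamma\frac{\mu'(\cN(\gamma))}{P(\gamma)},$$
where $\gamma$ satisfies~\eqref{typical} and $\gamma^*$ is close to the skeleton of $\zeta$. The inner sum is at most $\exp(2k^{24}+k)$, and the claim follows.

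\medskip
By the claim and Lemma~\ref{flat}, with probability at least $1-3|V|e^{-k}$ every $\zeta_j$, $j\ge1$, is flat for its measure $\mu$. The set of fixed `$-$' spins shrinks as $j$ grows, so the sites of $\Lambda$ at which $\zeta_{j-1}$ and $\zeta_j$ differ are free for that measure. Each step then changes $G$ by at most $e^{-k}$. Hence
$$\Ex|G(\sigma)-G(\sigma')|\le4|V|e^{-k}\le e^{-k/2},$$
as required. This also completes the proof of Theorem~\ref{mix}.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{proof}

We return to $\Z^d$ and to the hypotheses of Theorem~\ref{main}. Let $Z_t$ be the stationary process started from $\mu^+$, and set $\varphi(t)=\Pr(Y_t(0)\ne Z_t(0))$. We first deduce from Theorem~\ref{mix}, as in~\cite{MT}, that $\varphi$ decays quickly.

\begin{lemma}\label{phi}
If $\log t\ge d^{400}$, then $\varphi(t)\le\exp\big(-\exp((\log t)^{1/400})\big)$.
\end{lemma}

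\begin{proof}
Let $\Lambda$ be the cube of radius $r=\lceil\exp((\log t)^{1/300})\rceil$ about the origin. By Theorem~\ref{mix}, the dynamics in $\Lambda$ couples in time $\sqrt t$ with probability at least $1/2$. So, by monotonicity,
$$\varphi(t)\le2^{-\lfloor\sqrt t\rfloor}+\pi_\Lambda\big(\sigma(0)=+\big)-\mu^+\big(\sigma(0)=+\big).$$
Under $\mu^+$, explore the `$-$' clusters in $\Lambda$ which touch its boundary. If they contain no neighbour of the origin, then the origin lies in a subset of $\Lambda$ with `$+$' boundary conditions, and is at least as likely to be `$+$' as under $\pi_\Lambda$. By Lemma~\ref{peierls}, the difference above is therefore at most $2de^{1-r}$, and the lemma follows.
\end{proof}

Say that a pair $(t,s)$ is \emph{good} if $s\ge d$, $t\le e^s$ and $q(t)\le\exp(-s^K)$, where $K=2003$ as before.

\begin{lemma}\label{iterate}
If $(t,s)$ is good and $s^{2000}\le s'\le s^{2001}$, then $(e^{s'},s')$ is good.
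\end{lemma}

\begin{proof}
Set $t'=e^{s'}$, $r=\lceil e^{2s}\rceil$ and $m=\lceil2(s')^K\rceil$. Since $s\ge d$ is large, $m\le e^{s/2}$. Let $Q'$ be the cube of radius $\lceil t'\rceil^2$ about the origin, so that $|Q'|\le\exp(3s^{2002})$. We shall show that $X_{t'}(0)=Y_{t'}(0)$ outside a bounded number of events of probability at most $e^{-m}$.

For $x\in Q'$, run $X$ and $Y$ in the cube of radius $r$ about $x$ with `$+$' boundary conditions, and let $E_x$ be the event that they differ at $x$ at time $t$. By Observation~\ref{cone}, $\Pr(E_x)\le2\exp(-s^K)$, and we may assume that $E_x$ holds at every $x\in Q'$ with $X_t(x)\ne Y_t(x)$. We may also assume that the origin at time $t'$ is not affected by the spins outside $Q'$ at time $t$.

The events $E_x$ are independent for sites at mutual $\ell^\infty$-distance more than $2r$. The probability that $m$ such events occur is at most $(2|Q'|\exp(-s^K))^m\le e^{-m}$. So we may assume that
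\begin{equation}\label{W}
X_t=Y_t\quad\text{on }Q'\setminus W,
\end{equation}
where $W$ is a union of at most $m$ cubes of radius $2r$ with centres in $Q'$. Note that $|W|\le\exp(4s^2)$.

Suppose first that $\beta\le e^s$. For a fixed $W$, start two processes at time $t$: one from all `$+$', and the other from $Z_t$ with the spins in $W$ changed to `$-$'. The latter initial state has density at most $(1+e^{4\beta d})^{|W|}$ with respect to $\mu^+$. If~\eqref{W} holds then, since $Z_t\le Y_t$, both $X_{t'}(0)$ and $Y_{t'}(0)$ lie between the spins of these two processes. Summing over $W$, the probability that they differ is at most
$$(|Q'|+1)^m\,(1+e^{4\beta d})^{\exp(4s^2)}\,\varphi(t'-t)\le\exp\big(e^{s^4}-e^{s^{4.9}}\big)\le e^{-m},$$
by Lemma~\ref{phi}.

Suppose now that $\beta>e^s$. Outside an event of probability $e^{-m}$, there is no thermal ring within distance $r$ of $Q'$ before time $t'$. Then $Y_t$ is entirely `$+$' on $Q'$. By~\eqref{W}, it is enough to show that the zero-temperature process started at time $t$, with `$-$' spins exactly on $W$, is entirely `$+$' by time $t'$.

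Whenever two of the cubes covering $W$ are within $\ell^\infty$-distance $2$, replace them by a smallest cube containing both. We end with at most $m$ cubes, of side at most $m(4r+2)\le e^{4s}$, and no site is adjacent to two of them. The `$-$' spins never leave these cubes. By Lemma~\ref{zero}, each cube becomes entirely `$+$' with probability at least $1/2$ in each interval of length $C\exp(4s^2)$. The probability that one survives until time $t'$ is much less than $e^{-m}$.

In either case $q(t')\le Ce^{-m}\le\exp(-(s')^K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{start}, the pair $(t_0,d)$ is good. By Lemma~\ref{iterate} and induction, $(e^s,s)$ is good whenever $s=d^x$, with $2000^j\le x\le2001^j$ for some $j\ge1$. These intervals contain every sufficiently large $x$. Hence $q(t)\le\exp(-(\log t)^K)$ for all large $t$, and so the law of $X_t$ converges to $\mu^+$.

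Finally, if $X$ and $Y$ differ at the origin at some time in $[j,j+1]$, then with conditional probability at least $1/e$ its clock does not ring again before time $j+1$. This event therefore has probability at most $e\,q(j+1)$. The Borel--Cantelli lemma and translation invariance complete the proof.
\end{proof}

\end{document}
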